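\documentclass[letterpaper, DIV=11]{scrartcl}
\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathbb{E}\,}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ZZ}{\mathcal{Z}}

\begin{document}
\title{\raggedright Eigenstate thermalization and a many-body mobility edge for hierarchical quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract} We consider quantum spins on $\mathbb{Z}^d$ in a random field, coupled by Gaussian interactions on a hierarchy of cubes. The norms of the interactions decay exponentially in the volume. For every coupling strength, we prove a sharp dynamical transition at an explicit value of the entropy density. Above this value, all eigenstates are thermal and the infinite system returns to equilibrium. Below it, there is a complete set of quasi-local integrals of motion. In particular, a spin chain with exponentially decaying interactions can have a many-body mobility edge.

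\section{Introduction}

Basko, Aleiner and Altshuler~\cite{BAA} and Gornyi, Mirlin and Polyakov~\cite{GMP} predicted that an interacting disordered system can be localized at low temperatures and thermalize at high ones. Whether such a many-body mobility edge exists in finite dimensions is disputed. It appears in simulations~\cite{LLA}, but De Roeck, Huveneers, M\"uller and Schiulaz~\cite{DHMS} argued that mobile hot bubbles should destroy it.

The rigorous results treat the two sides separately. For chains, Imbrie~\cite{Imbrie} derives localization from an assumption on level statistics, subdiffusive transport is proved in~\cite{DGHP}, and localization at zero energy density in~\cite{EK}. De Roeck and Hannani~\cite{DHan} prove localization in the quantum sun model. Closest to a mobility edge is the theorem of Yin, Nandkishore and Lucas~\cite{YNL}, which localizes all eigenstates below a positive energy density. It needs an expander graph and does not establish a thermal phase. On the other side, the eigenstate thermalization hypothesis (ETH)~\cite{Deutsch,Srednicki} is known for mean-field ensembles~\cite{Benigni,CES,SHRE}, whose random part acts with full strength on the whole system. We know of no earlier Hamiltonian on $\mathbb{Z}^d$ with exponentially decaying interactions for which both phases have been proved, or for which ETH has been proved for every eigenstate in a range of energy densities.

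We construct one by following Dyson's use of hierarchical models~\cite{Dyson}. Von Soosten and Warzel~\cite{vSW} analyzed the ultrametric ensemble by building it recursively from direct sums and Dyson Brownian motions, and by tracking the resolvent along stochastic characteristics. We carry this idea over to many-body systems, where tensor products take the place of direct sums.

Let $k_n = 2n^3+1$, let $\Lambda_n \subset \mathbb{Z}^d$ be the centered cube of side $k_1\cdots k_n$, and set $L_n = |\Lambda_n|$ and $D_n = 2^{L_n}$. Each site carries a spin $1/2$ with Pauli matrix $Z_x$ and an independent field $h_x$, uniform on $[-1,1]$. We start from $H_0 = h_0Z_0$. The cube $\Lambda_n$ consists of $k_n^d$ translates of $\Lambda_{n-1}$. Fix $n$ of them, not including the central one, and call their spins \emph{free}. The others are the \emph{blocks} of level $n-1$. The central block carries $H_{n-1}$ and the remaining blocks carry independent copies of it. Given $\lambda,\kappa>0$, define
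\begin{equation}\label{eq:model}
H_n = H_n^0 + \sigma_n X_n, \qquad H_n^0 = \sum_{\text{blocks } b} H_b + \sum_{\text{free } x} h_x Z_x .
\end{equation}
Here $X_n$ is an independent $D_n\times D_n$ GUE matrix with density proportional to $e^{-\tr X^2/2}$, and
\[ \sigma_n = J_n D_n^{-1/2} = \lambda e^{-s_cL_n}, \qquad J_n = \lambda e^{-\kappa L_n/2}, \qquad s_c = \frac{\kappa+\log 2}{2}. \]
The interaction $\sigma_nX_n$ has norm close to $2J_n$, and blocks of each level fill a positive fraction of $\mathbb{Z}^d$.

Let $\omega_{\beta,n}$ be the Gibbs state of $H_n$. Almost surely $\|\sigma_nX_n\|\le 3J_n$ for large $n$. By Duhamel's formula, the dynamics and the Gibbs states then have infinite-volume limits $\alpha_t$ and $\omega_\beta$. For $A$ supported in $\Lambda_n$,
\begin{equation}\label{eq:limits}
\|\alpha_t(A) - e^{itH_n}Ae^{-itH_n}\| \le C|t|J_{n+1}\|A\|, \qquad |\omega_\beta(A)-\omega_{\beta,n}(A)| \le C|\beta| J_{n+1}\|A\| .
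\end{equation}
As a limit of Gibbs states, $\omega_\beta$ is a KMS state for $\alpha_t$~\cite{BR}. We write $\|A\|_\beta^2 = \omega_\beta(A^*A)$.

Lemma~\ref{lem:thermo} shows that the pressure $F(\beta) = \lim L_n^{-1}\log\tr e^{-\beta H_n}$ is deterministic and $C^2$. The energy and entropy densities are
\[ \mathcal{E}(\beta) = -F'(\beta), \qquad s(\beta) = F(\beta)-\beta F'(\beta), \]
and $s$ decreases strictly from $\log 2$ to $0$ as $|\beta|$ grows. If $\kappa<\log 2$, there is therefore exactly one $\beta_c \in (0,\infty)$ with $s(\beta_c)=s_c$. Our first result is ETH in its strong form for $|\beta|<\beta_c$.

\begin{theorem}\label{thm:eth} Let $I$ be a compact interval on which $s>s_c$. Almost surely, every local observable $A$ satisfies
\[ \lim_{n\to\infty}\ \max_{\psi}\ \big|\langle\psi,A\psi\rangle - \omega_\beta(A)\big| = 0, \]
where $\psi$ runs over all normalized eigenvectors of $H_n$ whose eigenvalue equals $\mathcal{E}(\beta)L_n$ for some $\beta\in I$.
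\end{theorem}

In the same range of temperatures, the infinite system has no nontrivial conserved quantity.

\begin{theorem}\label{thm:ergodic} Almost surely, for all $\beta$ with $s(\beta)>s_c$ and all local $A$,
\[ \lim_{T\to\infty}\Big\| \frac1T\int_0^T\!\alpha_t(A)\,dt - \omega_\beta(A)\Big\|_\beta = 0 . \]
If in addition $\beta\neq0$, then for all local $A$ and $B$,
\[ \lim_{T\to\infty}\frac1T\int_0^T\! \big|\omega_\beta(B\alpha_t(A)) - \omega_\beta(B)\omega_\beta(A)\big|^2\,dt = 0 . \]
\end{theorem}

At lower temperatures, the same Hamiltonian remembers the eigenstate of a large cube for all times. Let $\mathcal{M}_\beta$ be the von Neumann algebra generated by the local observables in the GNS representation of $\omega_\beta$.

\begin{theorem}\label{thm:mbl} Almost surely, for each $\beta$ with $s(\beta)<s_c$ there is $c>0$ such that the following hold for all large $n$.
\begin{enumerate}
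\item If $A$ is supported in $\Lambda_n$ and commutes with $H_n$, then
\[ \sup_{t\in\mathbb{R}}\|\alpha_t(A)-A\|_\beta \le e^{-cL_{n+1}}\|A\|. \]
\item There are commuting, conserved, self-adjoint unitaries $\tilde Z_x\in\mathcal{M}_\beta$, $x\in\mathbb{Z}^d$, not depending on $n$, and unitaries $U_n$ on $\Lambda_n$, such that $U_n^*H_nU_n$ is a function of the $Z_x$ and
\[ \|\tilde Z_x - U_nZ_xU_n^*\|_\beta\le e^{-cL_{n+1}}, \qquad x \in \Lambda_n . \]
\end{enumerate}
\end{theorem}

The threshold is the resonance criterion of the Rosenzweig--Porter model. The last term in~\eqref{eq:model} has entries of size $\sigma_n$, while the level spacing of $H_n^0$ is about $e^{-sL_n}$. A related formula was proposed for quantum sun models on heuristic and numerical grounds in~\cite{PSVZ}.

At infinite temperature in $d=1$, the transition occurs when the interactions decay like $2^{-\ell/2}$ in their range $\ell$. This is the avalanche threshold predicted by De Roeck and Huveneers~\cite{DH}. For $d\ge2$, the interactions decay faster than any exponential of the range. If $\kappa<\log2$, they still thermalize the system for arbitrarily small $\lambda$, in line with the instability predicted in~\cite{DH}.

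The proofs view $\sigma_nX_n$ as a matrix Brownian motion, along whose characteristics the resolvent is a martingale~\cite{vSWRP,vSW}. In the hot phase, a characteristic carries information from the golden-rule width $\sigma_n^2e^{sL_n}$ to a scale at which single eigenvectors can be bounded. In the cold phase, it absorbs level shifts that may be far larger than the spacing. The main additional task is to show that the spectrum of $H_n^0$ is equidistributed in every exponentially thin energy shell of the hot phase.

Our results answer an existence question, and the model is built for that purpose. The hierarchy impedes the motion of bubbles, so the argument of~\cite{DHMS} for finite-range systems is not contradicted. What we show is that exponential decay of the interactions alone does not exclude a mobility edge. We prove nothing for finite-range Hamiltonians or at $\beta=\pm\beta_c$, and we obtain decay of correlations only on time average.

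Section~\ref{sec:sums} bounds the eigenvalue counts for sums of independent Hamiltonians, and Section~\ref{sec:dbm} analyzes one Brownian step. Section~\ref{sec:local} contains the thermodynamics and a local law for $H_n^0$. These ingredients are combined in Section~\ref{sec:proofs}.

\section{Local Bounds for Sums of Independent Spectra}\label{sec:sums}

From now on we often drop the index $n$ and write $L' = L_{n-1}$. The parameter $\beta$ stays in a fixed compact set. The constants $C,c>0$ may depend on this set and on $d,\lambda,\kappa$. The \emph{cells} of $\Lambda_n$ are its blocks of level $n-1$ and its $f = nL'$ free spins. The ratio $q = L/L'$ is polynomial in $n$, whereas $L'$ grows faster than exponentially. For large $n$ we thus have
\[ q\le L', \qquad L\le e^{L'}, \qquad L' = o(f), \qquad \sqrt L\le f = o(L). \]

\begin{lemma}\label{lem:density} Let $H^0$ be a fixed hermitian $D\times D$ matrix and list the eigenvalues of $H^0+\sigma X$ in uniformly random order. Given all the others, each eigenvalue has a density bounded by $D/\sigma$.
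\end{lemma}
\begin{proof}
Condition also on the eigenvectors. By Weyl's integration formula, the density is proportional to $P(x)^2e^{-(x-m)^2/2\sigma^2}$, where $m\in\mathbb{R}$ and $P$ is a real polynomial of degree $D-1$. In the variable $(x-m)/\sigma$, it is the square of a unit vector in the span of the first $D$ Hermite functions. These functions are bounded by one~\cite{Indritz}, so the Cauchy--Schwarz inequality gives the claim.
\end{proof}

In particular,
\begin{equation}\label{eq:gap}
\mathbb{P}\big(\text{two eigenvalues of $H_n$ are within distance $x$}\big) \le D_n^3\,x/\sigma_n .
\end{equation}
So the spectrum is simple, and almost surely all gaps exceed $e^{-CL_n}$ for large $n$.

Now fix a nonempty subfamily of the cells. Let the vector $\xi$ list the randomly ordered eigenvalues of its blocks and the fields of its free spins. The sum of the cell Hamiltonians has a product eigenbasis $e_i$ with eigenvalues $a_i = v_i\cdot\xi$. The $v_i$ are distinct, nonzero, deterministic vectors with entries in $\{0,\pm1\}$. The Gibbs weights $p_i\propto e^{-\beta a_i}$ factorize over the cells. By Lemma~\ref{lem:density} and successive conditioning, any $k$ coordinates of $\xi$ have a joint density at most $e^{CkL'}$ given the rest.

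\begin{lemma}\label{lem:pair} For every measurable $g\ge0$,
\[ \ee\sum_{i\ne j}p_ip_j\,g(a_i-a_j)\le e^{CL'}\|g\|_1 . \]
\end{lemma}
\begin{proof}
Choose a cell in which $i$ and $j$ differ, together with their two states there. This can be done in at most $L4^{L'}$ ways. Bound the two weights of that cell by one, and integrate over one of its coordinates that occurs in $a_i-a_j$. The weights of the other cells do not depend on this coordinate and sum to one.
\end{proof}

A higher-moment version controls all energies at once.

\begin{theorem}\label{thm:uniform} Let $\delta>0$, and let $g\ge0$ be deterministic with Lipschitz constant at most $e^{C_0L}$. Outside an event of probability $e^{-L}$, the bound $\|\xi\|_\infty\le L$ implies
\[ \sup_{|x|\le2L^2}\ \sum_{i:\,p_i\le\delta}p_i\,g(x-a_i)\le e^{CL'}\big(\|g\|_1+\delta\|g\|_\infty\big)+e^{-L}, \]
where $C$ also depends on $C_0$.
\end{theorem}
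\begin{proof}
Fix $x$ and expand the $q$-th power of the sum over tuples $(i_1,\dots,i_q)$. Call $i_r$ new if $v_{i_r}$ is not in the span of its predecessors. A subspace of dimension $k$ is parametrized by $k$ of the coordinates, so it contains at most $3^k$ of the $v_i$ (compare~\cite{Odlyzko}). Given the new indices, the sum over each other index is therefore at most $3^q\delta\|g\|_\infty$.

Suppose there are $k$ new indices. Their vectors have a nonzero minor on some set $T$ of $k$ coordinates, and there are at most $(L2^{L'})^k$ such sets. Fix $T$ and condition on the other coordinates. Divide $[-L,L]^T$ into $(2Lk)^k$ cubes of side $1/k$. On each cube, every $p_i$ is at most $e^{2|\beta|}$ times its value at the center, and these central values sum to one. The minor is a nonzero integer, so
\[ \int\prod_{r\text{ new}}g(x-a_{i_r})\,d\xi_T\le\|g\|_1^k . \]
With the density bound, the new indices contribute at most $(e^{CL'}\|g\|_1)^k$ to the expectation over the event $\|\xi\|_\infty\le L$.

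Summing over the positions of the new indices, the $q$-th moment on this event is at most
\[ \big(e^{CL'}\|g\|_1+3^q\delta\|g\|_\infty\big)^q . \]
Since $q\le L'$ and $qL'=L$, Markov's inequality gives the claim at $x$ with failure probability $e^{-C_1L}$. Here $C_1$ is arbitrarily large if $C$ is increased. A union bound over a grid of mesh $e^{-(C_0+1)L}$ completes the proof.
\end{proof}

\section{Estimates for Dyson Brownian Motion}\label{sec:dbm}

Let $H^0$ be a fixed hermitian matrix of any dimension. Let $X(u)$, $u\in[0,1]$, be the hermitian Brownian motion with $dX_{ij}\,dX_{kl}=\delta_{il}\delta_{jk}\,du$. We set
\[ H(u)=H^0+\sigma X(u), \qquad G_u(z)=(H(u)-z)^{-1}, \qquad S_u(z)=\sigma^2\tr G_u(z). \]
At fixed $z$, It\^o's formula gives
\begin{equation}\label{eq:ito}
dG=-\sigma G\,dX\,G+SG^2\,du .
\end{equation}
As in~\cite{vSWRP,vSW}, we follow the random characteristic
\[ \dot z_u=-S_u(z_u), \qquad z_0=w\in\mathbb{C}_+ . \]
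This cancels the drift, so $G=G_u(z_u)$ is a martingale as long as $\im z_u$ is bounded away from zero. For a fixed matrix $B$, the quadratic variation of $\tr BG$ grows at the rate $\sigma^2\|GBG\|_{\mathrm{HS}}^2$. We will also use the Ward identity $GG^*=\im G/\im z$.

The first result says that an isolated level keeps its eigenvector. Let $e_i$ and $a_i$ be the eigenvectors and eigenvalues of $H^0$, and define
\[ \Delta_i = 1-\max_\psi|\langle e_i,\psi\rangle|^2, \]
where $\psi$ runs over the normalized eigenvectors of $H(1)$.

\begin{lemma}\label{lem:stable} For every $\eta>0$,
\[ \ee\Delta_i\le N_i+\frac{8\sigma^2}{\eta^2}, \qquad N_i=\sum_{j\ne i}\frac{\eta^2}{(a_j-a_i)^2+\eta^2}. \]
\end{lemma}
\begin{proof}
By scaling we may take $\eta=1$, and we may assume $N_i\le1$. Start the characteristic at $w=a_i+\mathrm{i}$. Write $y=\im z_u$, and stop at time one or when $y=1/2$. The stopped martingales $\im G_{ii}$ and $\sum_{j\ne i}\im G_{jj}$ have means $1$ and $N_i$. The characteristic equation then gives $\ee(1-y)\le2\sigma^2$. Hence the process stops early with probability at most $4\sigma^2$.

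At the stopping time, let $(E_r,\psi_r)$ be the eigenpairs of $H(u)$. Put $m_r=|\langle e_i,\psi_r\rangle|^2$, $m=\max_r m_r$ and $g_r=y^2/|E_r-z_u|^2\le1$. Then
\[ y\sum_{j\ne i}\im G_{jj}=\sum_r(1-m_r)g_r\ge(1-m)\sum_rm_rg_r=(1-m)\,y\im G_{ii} . \]
Since $y\im G_{ii}\le1$, it follows that
\[ 1-m\le\sum_{j\ne i}\im G_{jj}+(1-y\im G_{ii}). \]
The last term has mean $\ee[(1-y)\im G_{ii}]\le4\sigma^2$. Adding the probability of stopping early proves the lemma.
\end{proof}

The second result concerns the opposite regime, in units where the golden-rule width is one. We bound eigenvector expectations by a product of two resolvents, as in~\cite{CES}. All constants in the theorem and its proof are absolute.

\begin{theorem}\label{thm:mix} Let $A$ be hermitian with $\|A\|\le2$, and let $\sigma^{7/4}\le\theta\le\sigma^{5/4}$. Suppose that
\[ \im S_0(w)=1, \qquad \im w=1+\theta, \qquad |S_0'(w)|\le\tfrac1{10}, \qquad \tr A\im G_0(w)=0 . \]
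If $\sigma$ is small enough, then the following holds with probability at least $1-\exp(-\sigma^{-1/10})$. Every normalized eigenvector $\psi$ of $H(1)$ with eigenvalue within $\theta$ of $\re(w-S_0(w))$ satisfies
\[ |\langle\psi,A\psi\rangle|\le C\sigma^{1/16}. \]
\end{theorem}
\begin{proof}
Set $\eta_u=1+\theta-u$ and $K=\sigma^{-1/16}$, so that $K\sigma^2/\theta\le\sigma^{3/16}$. Stop all processes when $\im z_u\le\eta_u/2$ or $\im S_u(z_u)\ge2$. Until then, $\|G\|\le2/\eta_u$ and $\sigma^2\|G\|_{\mathrm{HS}}^2\le4/\eta_u$. For $B\in\{1,A\}$ let
\[ T^B=\sigma^2\tr BG, \qquad Y^B=\sigma^2\tr BG^2 . \]
The process $T^B$ is a martingale. Differentiating~\eqref{eq:ito} in $z$ shows that, along the characteristic,
\begin{equation}\label{eq:Y}
dY^B=Y^1Y^B\,du+dM^B
\end{equation}
with a martingale $M^B$ starting at zero.

The quadratic variations of $T^B$ and $M^B$ grow at rates at most $C\sigma^4\eta_u^{-3}$ and $C\sigma^4\eta_u^{-5}$. Apply the exponential martingale inequality for each dyadic range of $\eta_u$. Except with probability $C\log(1/\sigma)e^{-cK^2}$, we obtain for all $u$ up to the stopping time
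\begin{equation}\label{eq:mart}
|T^B_u-T^B_0|\le K\sigma^2/\eta_u, \qquad |M^B_u|\le K\sigma^2/\eta_u^2 .
\end{equation}
Since $T^1_u=S_u(z_u)$, this implies
\begin{equation}\label{eq:path}
|z_u-w+uS_0(w)|\le K\sigma^2\log(2/\theta)\le\theta/4 .
\end{equation}
Thus no stopping occurs on the event~\eqref{eq:mart}.

As long as $|Y^1_u|\le\frac14+2K\sigma^2/\eta_u^2$, we have
\[ \int_0^u|Y^1|^2\le\frac18+\frac{K\sigma^2}{2\eta_u^2}. \]
Because $|Y_0^1|\le1/10$, equations~\eqref{eq:Y} and~\eqref{eq:mart} strictly improve the assumed bound, which therefore holds on $[0,1]$. In particular $\int_0^1|Y^1|\le1$. Since $|Y^A_0|\le2$, Gr\"onwall's inequality yields
\begin{equation}\label{eq:YA}
|Y^A_u|\le C\big(1+K\sigma^2/\eta_u^2\big).
\end{equation}

Now consider $R=\sigma^2\tr(\im G\,A\,\im G\,A)\ge0$, which starts from $R_0\le4$. The rule $\tr(dX\,P\,dX\,Q)=\tr P\,\tr Q\,du$ shows that its drift is
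\[ \frac12\left[\Big(\frac{\im T^A}{\im z_u}\Big)^2-\re\big[(Y^A)^2\big]\right]. \]
We have $\im T^A_0=0$. By~\eqref{eq:mart} and~\eqref{eq:YA}, the sum of $R_0$ and the integrated drift is at most
\[ b=C\big(1+K^2\sigma^4/\theta^3\big). \]
With $Q=A\im G\,A\ge0$, the martingale part of $R$ has quadratic variation rate at most
\[ 4\sigma^6\|GQG\|_{\mathrm{HS}}^2\le\frac{4\sigma^6}{(\im z_u)^2}\big(\tr Q\im G\big)^2\le\frac{16\sigma^2R^2}{\eta_u^2}. \]
If we also stop when $R=3b$, its total quadratic variation is at most $Cb^2\sigma^{1/4}$. So it exceeds $b$ with probability at most $\exp(-c\sigma^{-1/4})$. Outside the exceptional events, we conclude that $R_1\le2b$.

For $\psi$ as in the statement, \eqref{eq:path} shows that the eigenvalue of $\im G_1(z_1)$ on $\psi$ is at least $c/\theta$. Expand $R_1$ in the eigenbasis, where all terms are nonnegative, and keep one term:
\[ |\langle\psi,A\psi\rangle|^2\le\frac{C\theta^2R_1}{\sigma^2}\le C\Big(\frac{\theta^2}{\sigma^2}+\frac{K^2\sigma^2}{\theta}\Big)\le C\sigma^{1/8}. \qedhere \]
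\end{proof}

\section{Local Bounds for the Hierarchical Model}\label{sec:local}

We begin with the thermodynamics. Let $\ZZ_n$, $\ZZ_n^0$ and $\ZZ_b$ be the partition functions of $H_n$, $H_n^0$ and $H_b$. All $C^k$-norms refer to a compact interval of $\beta$.

\begin{lemma}\label{lem:thermo} There is a deterministic even function $F$ with $F''>0$ such that, almost surely, $L^{-1}\log\ZZ_n$ and $L^{-1}\log\ZZ_n^0$ converge to $F$ in $C^2$. The entropy $s$ decreases strictly from $\log2$ to $0$ on $[0,\infty)$. Moreover, almost surely for large $n$, every block $b$ of level $n-1$ in $\Lambda_n$ satisfies
\begin{equation}\label{eq:cells}
\|H_b\|+\|\log\ZZ_b\|_{C^4}\le n^{1/4}L' .
\end{equation}
\end{lemma}
\begin{proof}
Let $V_r=\sigma_rX_r$ and $\Psi_r=\log\ZZ_r-\log\ZZ_r^0$. Adding $V_r$ moves each ordered eigenvalue by at most $\|V_r\|$. Interpolating the eigenvalues linearly gives
\[ |\Psi_r^{(k)}(\beta)|\le C(1+|\beta|)\big(1+\|H_r^0\|+\|V_r\|\big)^k\|V_r\|, \qquad 0\le k\le4 . \]
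All moments of $\|V_r\|/J_r$ are bounded in $r$. Furthermore, $\log\ZZ_n$ is the sum of $\log(2\cosh\beta h_x)$ over all sites and of one copy of $\Psi_r$ for each block of level $1\le r\le n$, counting $\Lambda_n$ itself. By Minkowski's inequality, all moments of $\|H_n\|/L_n$ and $\|\log\ZZ_n\|_{C^4}/L_n$ are bounded. There are only polynomially many blocks of level $n-1$, so~\eqref{eq:cells} follows from the Borel--Cantelli lemma.

Let $\varrho_r=\prod_{m>r}(1-m/k_m^d)$ be the fraction of sites in blocks of level $r$. The same decomposition shows that $L^{-1}\ee\log\ZZ_n$ converges in $C^4$. For every $r$, the limit can be written as
\begin{equation}\label{eq:F}
F=\frac{\varrho_r}{L_r}\,\ee\log\ZZ_r+(1-\varrho_r)\,\ee\log(2\cosh\beta h_0)+\sum_{m>r}\frac{\varrho_m}{L_m}\,\ee\Psi_m .
\end{equation}
It is even because $H_n$ and $-H_n$ have the same law.

The cells are independent, so the first three derivatives of $\log\ZZ_n^0$, and the function itself, have variance at most $CLL'$. By Sobolev's inequality, the $C^2$-norm of the centered function $L^{-1}\log\ZZ^0_n$ has second moment at most $CL'/L\le Cn^{-3}$. This is summable, and $\Psi_n\to0$, so we obtain almost sure convergence.

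The first term in~\eqref{eq:F} is convex. The second has second derivative at least $c/k_{r+1}^d$, and the third has second derivative $O(L_{r+1}J_{r+1})$. Taking $r$ large proves $F''>0$, and $s'=-\beta F''$ gives the monotonicity.

Finally, apply $1-\beta\partial_\beta$ to~\eqref{eq:F} at $\beta=e^{C'L_r}$, and let $r\to\infty$. For large $C'$, \eqref{eq:gap} shows that the Gibbs entropy of $H_r$ tends to zero in probability. It is also at most $L_r\log2$, so the first term vanishes in the limit. The other two are at most $(1-\varrho_r)\log2$ and $C\beta^2J_{r+1}$. Thus $s\to0$.
\end{proof}

Let $m=m(\beta)$ and $v=v(\beta)$ be the mean and variance of $H^0_n$ in its own Gibbs state. With $s=s(\beta)$, define
\[ \eta=e^{-(s+s_c)L/2}, \qquad \Gamma(x)=\frac{\pi\sigma^2\ZZ_n^0(\beta)\,e^{\beta x}}{\sqrt{2\pi v}} . \]
By Lemma~\ref{lem:thermo}, $v$ is comparable to $L$, and
\begin{equation}\label{eq:Gamma}
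\Gamma(x)=\sigma^2e^{sL+o(L)} \qquad\text{for } |x-m|\le2 .
\end{equation}
For an interval $I$ we write $I_n=I\cap L^{-2}\mathbb{Z}$. The following local law is the input for Theorem~\ref{thm:mix}.

\begin{theorem}\label{thm:locallaw} Let $I$ be a compact interval on which $s>s_c$, and let $B$ be a local hermitian observable with $\|B\|\le1$. Almost surely,
\[ \sigma^2\im\tr B(H^0_n-x-\mathrm{i}y)^{-1}=\Gamma(x)\big(\omega_\beta(B)+o(1)\big)+O(J^2y) \]
uniformly in $\beta\in I_n$, $|x-m|\le2$ and $\eta\le y\le\sqrt J$.
\end{theorem}

Let $P_y(r)=y/(\pi(r^2+y^2))$. Using all cells, let $\nu_B=\sum_ip_i\langle e_i,Be_i\rangle\delta_{a_i}$. We will show that
\begin{equation}\label{eq:flat}
P_y*\nu_B(x)=\frac{\omega_\beta(B)+o(1)}{\sqrt{2\pi v}} .
\end{equation}
Fix a real Schwartz function $\phi$ whose Fourier transform equals one on $[-1,1]$ and vanishes outside $[-2,2]$. We treat the low-frequency part $P_y*\phi*\nu_B$ and the remainder separately. The Gibbs energy distribution of one free spin has a characteristic function $\chi_x$ with
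\begin{equation}\label{eq:chi}
|\chi_x(\zeta)|^2=1-\frac{\sin^2(\zeta h_x)}{\cosh^2(\beta h_x)} .
\end{equation}

\begin{proof}[Proof of the low-frequency estimate]
In Fourier space one sees that $P_y*\phi*\nu_B=\phi*\nu_B+O(y)$. Let $\tilde\nu$ be the Gibbs energy distribution of all cells except the central one. Denote its mean, variance and characteristic function by $\tilde m$, $\tilde v$ and $\tilde\chi$. By~\eqref{eq:cells}, the central cell has energy variance $o(L)$, so $\tilde v=v(1+o(1))$.

Also by~\eqref{eq:cells}, each block has fourth central moment at most $C(n^{1/4}L')^2$. The sum of the third absolute central moments of the cells, divided by $\tilde v^{3/2}$, is therefore at most
\[ \ell=Cn^{3/8}(L'/L)^{1/2}=o(1). \]
The standard estimate~\cite[Chapter~V, Lemma~1]{Petrov} states that
\[ \big|e^{-\mathrm{i}\zeta\tilde m}\tilde\chi(\zeta)-e^{-\tilde v\zeta^2/2}\big|\le16\,\ell\,\tilde v^{3/2}|\zeta|^3e^{-\tilde v\zeta^2/3} \qquad\text{for } |\zeta|\sqrt{\tilde v}\le\frac1{4\ell}. \]
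This covers $|\zeta|\le cn^{-3/8}/\sqrt{L'}$.

Almost surely, the free spins satisfy $\sum h_x^2\ge f/4$ for large $n$. Then~\eqref{eq:chi} gives $|\tilde\chi(\zeta)|\le e^{-cf\zeta^2}$ on $[-2,2]$. The remaining frequencies thus contribute at most $Cf^{-1/2}e^{-cn^{1/4}}=o(L^{-1/2})$ to the Fourier inversion formula. Uniformly in $r\in\mathbb{R}$, we obtain
\[ \phi*\tilde\nu(r)=\frac{e^{-(r-\tilde m)^2/2\tilde v}+o(1)}{\sqrt{2\pi v}} . \]
For large $n$, the observable $B$ is supported in the central cell. Hence $\nu_B$ is the convolution of $\tilde\nu$ with a signed measure of total mass $\omega_{\beta,n-1}(B)$. This measure is dominated by the energy distribution of the central cell, whose width is $o(\sqrt L)$. Together with~\eqref{eq:limits}, this shows that $P_y*\phi*\nu_B(x)$ equals the right side of~\eqref{eq:flat}.
\end{proof}

For the high frequencies, we first gain smallness in $L^2$ and then use fresh randomness to make it uniform. A similar two-step argument for random subset sums appears in~\cite{EH}.

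\begin{proof}[Proof of the high-frequency estimate]
Let $Q_y=P_y-P_y*\phi$. Then $|Q_y(r)|\le C/r^2$, and $Q_y=P_{y-\eta}*Q_\eta$ for $y>\eta$. We must show that $Q_y*\nu_B(x)=o(L^{-1/2})$.

Divide the free spins into two nearly equal groups and write
\[ \nu_B=(\mu_B^{\le}+\mu_B^{>})*\nu'*\nu'' . \]
Here $\nu'$ and $\nu''$ are the energy distributions of the two groups. The measures $\mu_B^\le$ and $\mu_B^>$ come from the joint configurations of the blocks whose Gibbs weight is at most $\eta$ and more than $\eta$, respectively.

If $|a_i-m|\le f$, then $p_i=e^{-sL+o(L)}$. The block part of such a configuration has weight at most $e^{Cf}p_i$, which is less than $\eta$ because $s>s_c$. So $\mu_B^>*\nu'*\nu''$ is supported at distance at least $f$ from $m$, and it contributes $O(f^{-2})$.

By~\eqref{eq:cells}, we may restrict to the event $\|\xi\|_\infty\le L$, on which all energies lie in $[-L^2,L^2]$. Apply Theorem~\ref{thm:uniform} to the blocks, with $g=P_\eta$ and $\delta=\eta$. It gives $\|P_\eta*\mu_1^\le\|_\infty\le e^{CL'}$. The function $g_1=Q_\eta*\mu_B^\le$ then satisfies
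\[ \|g_1\|_\infty+\|g_1\|_2^2\le e^{CL'}, \]
and its Fourier transform vanishes on $[-1,1]$.

Condition on the blocks. By~\eqref{eq:chi}, we have $\ee|\chi_x(\zeta)|^2\le1-c$ for $|\zeta|\ge1$. Plancherel's theorem and Markov's inequality show that, except with probability $e^{-cf}$, the function $g_2=|g_1*\nu'|^2$ obeys
\[ \|g_2\|_1\le e^{-cf}, \qquad \|g_2\|_\infty\le e^{CL'} . \]
Its Lipschitz constant is at most $e^{CL}$.

Now condition also on the first group. All Gibbs weights of the second group are at most $\delta=e^{-cf}$. Jensen's inequality and Theorem~\ref{thm:uniform} give
\[ |g_1*\nu'*\nu''|^2\le g_2*\nu''\le e^{CL'-cf} \qquad\text{on } [-2L^2,2L^2]. \]
Outside this interval, the decay of $Q_\eta$ gives $|g_1*\nu'*\nu''|\le CL^{-4}$. Thus the bound $CL^{-4}$ holds everywhere, and it is preserved under convolution with $P_{y-\eta}$. The failure probabilities are summable over $\beta\in I_n$ and $n$, which proves~\eqref{eq:flat}.
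\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:locallaw}]
The left side of the claim equals
\[ \pi\sigma^2\ZZ_n^0\,e^{\beta x}\int e^{\beta(a-x)}P_y(x-a)\,\nu_B(da). \]
Eigenvalues with $|a-x|>1$ contribute at most $\sigma^2Dy=J^2y$ to this expression. In the rest of the integral we replace $e^{\beta(a-x)}$ by one. Splitting at $|a-x|=\sqrt y$ and using~\eqref{eq:flat} for $B=1$ shows that this changes the integral by $O(\sqrt y)=o(L^{-1/2})$. Extending it back to the whole line costs $O(y)$. Now apply~\eqref{eq:flat}.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proof}\label{sec:proofs}

In each application of Section~\ref{sec:dbm}, we condition on $H_n^0$ and realize $X_n$ as $X(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
It suffices to treat one hermitian $A$ with $\|A\|\le1$, since countably many such observables span the local algebra. Enlarge $I$ slightly to an interval $I'$ on which $s>s_c$. By Lemma~\ref{lem:thermo}, every energy $\mathcal{E}(\beta')L$ with $\beta'\in I$ lies within $1$ of $m(\beta)$ for some $\beta\in I'_n$, and then $\beta-\beta'=o(1)$. By~\eqref{eq:limits}, $\omega_\beta(A)$ is continuous in $\beta$. So we need only prove that $\langle\psi,A\psi\rangle=\omega_\beta(A)+o(1)$, uniformly in $\beta\in I_n'$ and in the eigenvectors with eigenvalue within $1$ of $m(\beta)$.

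Fix such a $\beta$ and an energy $E$ with $|E-m|\le1$. Put $z=E+\mathrm{i}\eta$. The map $w\mapsto z+S_0(w)$ sends the half-plane $\im w\ge\eta$ into a bounded part of itself. By Brouwer's theorem, there is $w$ with
\[ w-S_0(w)=z, \qquad \im w=\eta+\im S_0(w). \]
The Cauchy--Schwarz inequality and the Ward identity give
\[ |w-z|^2=|S_0(w)|^2\le\sigma^2D\,\frac{\im S_0(w)}{\im w}\le J^2 . \]
Theorem~\ref{thm:locallaw} therefore applies at $w$. By~\eqref{eq:Gamma} we have $\eta=o(\Gamma(E))$, so the theorem with $B=1$ shows that both $\im w$ and $\Gamma:=\im S_0(w)$ equal $\Gamma(E)(1+o(1))$.

It also shows that $\im S_0=\Gamma(1+o(1))$ on the disc of radius $\Gamma/2$ around $w$. The gradient estimate for harmonic functions then gives $S_0'(w)=o(1)$. Taking $B=A$, we find
\[ a:=\frac{\tr A\im G_0(w)}{\tr\im G_0(w)}=\omega_\beta(A)+o(1). \]

Divide all energies by $\Gamma$. By~\eqref{eq:Gamma}, the rescaled parameters are
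\[ \frac\sigma\Gamma=e^{-(s-s_c)L+o(L)}, \qquad \theta=\frac\eta\Gamma=e^{-\frac32(s-s_c)L+o(L)} . \]
Thus Theorem~\ref{thm:mix} applies to $A-a$. Except with conditional probability $\exp(-e^{cL})$, every eigenvector with eigenvalue within $\eta$ of $E$ satisfies
\[ |\langle\psi,A\psi\rangle-a|\le e^{-cL}. \]
A union bound over $\beta\in I'_n$ and over a grid of $E$ with mesh $\eta$, followed by the Borel--Cantelli lemma, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
We work on the event where Theorem~\ref{thm:eth} holds for all admissible intervals with rational endpoints. Let $A$ be hermitian with $\omega_\beta(A)=0$, and let $\bar A_n$ be its diagonal part in the eigenbasis of $H_n$.

By Lemma~\ref{lem:thermo}, the energy density concentrates at $\mathcal{E}(\beta)$ in the state $\omega_{\beta,n}$. Theorem~\ref{thm:eth} and~\eqref{eq:limits} therefore imply $\|\bar A_n\|_\beta\to0$. All gaps of $H_n$ exceed $e^{-CL_n}$, so
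\[ \Big\|\frac1T\int_0^T\!\alpha_t(A)\,dt-\bar A_n\Big\|\le\Big(\frac{2D_ne^{CL_n}}{T}+CTJ_{n+1}\Big)\|A\| . \]
The right side tends to zero for $T=e^{C'L_n}$ with $C'$ large, because $L_{n+1}/L_n\to\infty$. By the mean ergodic theorem, the time averages converge in the GNS space as $T\to\infty$. We have shown that the limit is zero, which is the first claim.

For the second claim we use an argument going back to Jadczyk~\cite{Jadczyk}. The GNS vector of a KMS state is separating for $\mathcal{M}_\beta$~\cite{BR}. So the first claim implies that every conserved element of $\mathcal{M}_\beta$ is a scalar.

Suppose the generator of the dynamics has an eigenvalue $x\ne0$. For a suitable local $A$, the averages of $e^{-\mathrm{i}tx}\alpha_t(A)$ then converge weakly to a nonzero $Y\in\mathcal{M}_\beta$ with $\alpha_t(Y)=e^{\mathrm{i}tx}Y$. Both $Y^*Y$ and $YY^*$ are conserved, so both equal $\|Y\|^2$. The KMS condition reads $\omega_\beta(YY^*)=e^{-\beta x}\omega_\beta(Y^*Y)$, which is impossible for $\beta\ne0$. The spectrum is therefore continuous on the orthogonal complement of the GNS vector. Wiener's theorem now gives the second claim.
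\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mbl}]
Let $I$ be a compact interval on which $s<s_c$. We first show that, almost surely for large $n$,
\begin{equation}\label{eq:stable}
\sum_ip_i\Delta_i\le e^{-cL} \qquad\text{for all }\beta\in I .
\end{equation}
Since $\|H_n^0\|\le L^2$ for large $n$, the weights change by a bounded factor between neighboring points of $I_n$. So it suffices to take $\beta\in I_n$. Fix $0<\varepsilon<\frac14\min\{\kappa,\,s_c-\max_Is\}$, and call $i$ typical if $p_i\ge e^{-(s+\varepsilon)L}$.

For small $\gamma>0$, Lemma~\ref{lem:thermo} bounds the total weight of the atypical indices by
\[ e^{-\gamma(s+\varepsilon)L}\,\frac{\ZZ_n^0((1-\gamma)\beta)}{\ZZ_n^0(\beta)^{1-\gamma}}=e^{(-\gamma\varepsilon+O(\gamma^2)+o(1))L}\le e^{-cL}. \]

For typical $i$, we use Lemma~\ref{lem:stable} with $\eta=\sigma e^{\varepsilon L}$. Every $j$ with $|a_j-a_i|\le1$ has $p_j\ge e^{-|\beta|}p_i$. Therefore
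\[ N_i\le\eta^2D+Ce^{(s+\varepsilon)L}\sum_{j\ne i}p_j\,\frac{\eta^2}{(a_i-a_j)^2+\eta^2}, \]
and Lemma~\ref{lem:pair} gives
\[ \ee\sum_{i\text{ typical}}p_i\Delta_i\le\lambda^2e^{(2\varepsilon-\kappa)L}+Ce^{(s-s_c+2\varepsilon)L+CL'}+8e^{-2\varepsilon L}\le e^{-cL}. \]
Markov's inequality and the Borel--Cantelli lemma yield~\eqref{eq:stable}. Countably many intervals $I$ cover all relevant $\beta$.

For each $i$ with $\Delta_i<1/2$, let $W_ne_i$ be the eigenvector of $H_n$ closest to $e_i$. These eigenvectors are distinct. So $W_n$ extends to a unitary that maps the product eigenbasis of $H_n^0$ onto an eigenbasis of $H_n$.

Let $A$ be supported in $\Lambda_n$ and commute with $H_n$. Set $A_n=A$ and $A_{r+1}=W_{r+1}A_rW_{r+1}^*$ for $r\ge n$. The spectrum of $H_r$ is simple. By induction, $A_r$ is diagonal in the eigenbasis of $H_r$, and hence in the product eigenbasis of $H_{r+1}^0$. If $A_re_i=ae_i$, then $A_{r+1}-a$ annihilates $W_{r+1}e_i$. Consequently,
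\[ \|(A_{r+1}-A_r)e_i\|^2=\|(A_{r+1}-a)e_i\|^2\le8\|A\|^2\Delta_i . \]
On $\Lambda_{r+1}$, the state $\omega_\beta$ differs from the Gibbs state of $H^0_{r+1}$ by at most $CJ_{r+1}$ in norm. Thus~\eqref{eq:stable} implies
\begin{equation}\label{eq:cauchy}
\sum_{r\ge n}\|A_{r+1}-A_r\|_\beta\le e^{-cL_{n+1}}\|A\| .
\end{equation}
By~\eqref{eq:limits}, we have $\|\alpha_t(A_r)-A_r\|\to0$ as $r\to\infty$ for each fixed $t$. Since $\|\cdot\|_\beta$ is invariant under the dynamics,
\[ \|\alpha_t(A)-A\|_\beta\le2\limsup_{r\to\infty}\|A-A_r\|_\beta . \]
Together with~\eqref{eq:cauchy}, this proves the first claim after decreasing $c$.

For the second claim, let $U_0=1$ and $U_n=W_n(U_{n-1}\otimes U_n')$. Here $U_n'$ maps the joint eigenbasis of the $Z_x$ in the noncentral cells to the product eigenbasis of those cells. Then $U_n^*H_nU_n$ is a function of the $Z_x$, and $A=U_nZ_xU_n^*$ gives $A_r=U_rZ_xU_r^*$.

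These operators are uniformly bounded and the GNS vector is separating. By~\eqref{eq:cauchy}, they converge strongly to some $\tilde Z_x\in\mathcal{M}_\beta$ with the stated bound. Products of bounded, strongly convergent sequences converge strongly, so the $\tilde Z_x$ are commuting self-adjoint unitaries. They are conserved because $\|\alpha_t(A_r)-A_r\|\to0$.
\end{proof}

The last proof also shows that ETH fails when $s(\beta)<s_c$. Because of the free spins, the largest Gibbs weight of $H_n$ tends to zero. For a large fixed $n$, we can therefore choose a spectral projection $A$ of $H_n$ with $\omega_\beta(A)$ close to $1/2$. By~\eqref{eq:cauchy}, in every larger volume $\Lambda_r$ this fixed local observable is close to the spectral projection $A_r$ of $H_r$. With respect to the Gibbs weights, about half of the eigenstates then have $\langle\psi,A\psi\rangle$ near zero, and about half have it near one.

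\end{document}
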